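\documentclass[11pt, a4paper]{amsart}

\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}

\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}

\newcommand\bA{{\mathbb A}}
\newcommand\bC{{\mathbb C}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bR{{\mathbb R}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\bD{{\mathbf D}}
\newcommand\cM{{\mathcal M}}
\newcommand\cO{{\mathcal O}}
\newcommand\cV{{\mathcal V}}

\begin{document}
\title[Accumulation points of minimal log discrepancies]{Accumulation points of minimal log discrepancies of complete intersection quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Shokurov's conjecture on the accumulation points of minimal log discrepancies for finite quotients of klt local complete intersections, in every dimension. When the coefficients accumulate only at $1$, the accumulation points of the $n$-dimensional values are exactly the $(n-1)$-dimensional values of the same class.
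\end{abstract}

\maketitle

\section{Introduction}

All varieties in this paper are complex.

The minimal log discrepancy of a log canonical pair $(X,B)$ at a closed point $x$ is
$$\mld_x(X,B):=\min\{A_{X,B}(E)\ |\ E \textup{ is a prime divisor over $X$ with center }x\},$$
where $A_{X,B}$ denotes the log discrepancy. Shokurov conjectured that these numbers satisfy the ascending chain condition (ACC) when the dimension is fixed and the coefficients satisfy the descending chain condition. He also conjectured that their accumulation points come from smaller dimension, provided that the coefficients accumulate only at $1$ (see \cite{Sho,Bor,Amb06}).

For log canonical thresholds both statements are theorems. They are proved on smooth varieties in \cite{dFM,Kol08,dFEM} and in general by Hacon, McKernan and Xu \cite{HMX}. Less is known for minimal log discrepancies. Surfaces were treated by Alexeev and Shokurov (see \cite{Ale,Sho}). In dimension three, the ACC is proved for terminal pairs by Han, Liu and Luo \cite{HLL} and on smooth threefolds by Kawakita \cite{Kaw}, while Liu and Luo \cite{LL} find the second largest accumulation point. In arbitrary dimension, the accumulation points were determined by Borisov \cite{Bor} for toric varieties and by Ambro \cite{Amb06} for toric pairs.

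We study the following class, which has no toric restriction. Let $I\subset(0,1]$ be a set containing $1$. Let $Y$ be an affine klt variety which is locally a complete intersection, let a finite group $G$ act on $Y$, and let $\Delta=\sum b_jD_j$, where $b_j\in I$ and the $D_j$ are $G$-invariant effective Cartier divisors. Write $\pi\colon Y\to X=Y/G$ and define $B$ by $\pi^*(K_X+B)=K_Y+\Delta$. We call $(X,B)$ a \emph{complete intersection quotient}, and we put
$$\cM_n(I):=\{\mld_x(X,B)\ |\ (X,B)\textup{ as above is log canonical},\ \dim X=n\}$$
and $\cM_0(I):=\{0\}$. The class contains all germs of pairs with coefficients in $I$ on smooth varieties and on quotient singularities, and all klt hyperquotient singularities.

Our main result is the following.

\begin{thm}\label{main}
Suppose that $I$ has no accumulation point different from $1$. Then for every $n\ge1$ the set of accumulation points of $\cM_n(I)$ is $\cM_{n-1}(I)$. Moreover, $\cM_n(I)$ is closed and satisfies the ACC, and in decreasing order it has order type $\omega^n+1$.
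\end{thm}

Take for instance $I=\{1\}$. The theorem shows that every accumulation point of minimal log discrepancies of $n$-dimensional klt hyperquotient singularities is the minimal log discrepancy of an $(n-1)$-dimensional pair with standard coefficients. In particular it is rational. We do not prove the conjecture for arbitrary singularities.

The proof uses a uniform bound for contact loci. It is a form, for equations depending on the parameter of the arc, of the boundedness conjectured by Musta\c{t}\u{a} and Nakamura \cite{MN}. We write $\cO=\bC[[t]]$, and $|k|$ for the sum of the entries of a vector $k$.

\begin{thm}\label{bound}
Fix an integer $N$, a vector $b\in\bR_{>0}^s$ and a number $R>0$. There is a constant $K$ with the following property. Let $h_1,\dots,h_s\in\bC[\xi_1,\dots,\xi_N][[t]]$, and for $k\in\bZ_{\ge0}^s$ put
$$c(k):=\codim\{\xi\in\cO^N\ |\ \ord_t h_j(\xi)\ge k_j\textup{ for all }j\}.$$
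If $|\rho|\le R$ and the inequality $c(k)-b\cdot k\le\rho$ has a solution, then it has a solution with $|k|\le K$.
\end{thm}

We compute minimal log discrepancies by twisted arcs, following \cite{DL,EMY,ELM,NS1}. We then pass to a limit of the equations, as in \cite{dFM,Kol08}, and of the groups, as in \cite{Law,Bor}. At an accumulation point, either a coefficient tends to $1$ or some weight tends to $0$. In both cases the dimension drops.

The limit equations need not define a klt variety, and precise inversion of adjunction can fail for such quotients \cite{NS2}. So the limit variety may have the wrong minimal log discrepancy. In Proposition \ref{realize} we replace it by a klt stratum of a crepant toric modification. This step keeps the accumulation points inside the class.

\section{Proof of Theorem \ref{main}}

In this section we assume Theorem \ref{bound}, which is proved independently in Section 3.

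A \emph{valuation} means $v=q\ord_E$ with $q\in\bQ_{>0}$, and $A_Y(v)=qA_Y(E)$. If a finite group $G$ acts on $Y$, not necessarily faithfully, then $v$ is \emph{$G$-integral} if it takes integer values on the nonzero $G$-invariant rational functions. For a subvariety $Z\subsetneq Y$ we put
$$\mld_Z(Y,\Delta;G):=\inf\{A_Y(v)-v(\Delta)\ |\ v\textup{ is $G$-integral with center }Z\}.$$
By the ramification formula \cite[proof of Proposition 5.20]{KM}, this is the minimal log discrepancy of the quotient pair at the generic point of the image of $Z$.

If a valuation $v'$ centered on $Y\times\bA^1_t$ has nontrivial restriction $v$ to $Y$, then
\begin{equation}\label{prod}
A_{Y\times\bA^1}(v')-v'(t)\ge A_Y(v).
\end{equation}
Equality holds for the Gauss extensions $v'(\sum\varphi_lt^l)=\min_l(v(\varphi_l)+lq)$, $q\in\bQ_{>0}$. Both facts are seen on a smooth model of $Y$ that carries the divisor of $v$.

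A \emph{datum} $\bD=(\Lambda,f,b)$ in $N\ge0$ variables consists of
\begin{itemize}
\item a closed subgroup $\Lambda\subset\bR^N$ containing $\bZ^N$;
\item series $f_1,\dots,f_s\in\bC[[x_1,\dots,x_N]]$ without constant term which are \emph{semi-invariant}: for each $w\in\Lambda$, the class of $\langle w,\alpha\rangle$ modulo $\bZ$ is the same for all monomials $x^\alpha$ of $f_j$;
\item coefficients $b=(b_1,\dots,b_s)\in(0,1]^s$.
\end{itemize}
Its \emph{dimension} is $\dim\bD:=N-\#\{j\ |\ b_j=1\}$. It is \emph{finite} if $G=\Lambda/\bZ^N$ is finite. In that case $G$ acts diagonally on $\bA^N$.

A vector is \emph{positive} if all its entries are. For a positive $w\in\Lambda$ and $m\in\bR^s$, write $t^w\xi=(t^{w_1}\xi_1,\dots,t^{w_N}\xi_N)$ and define
\begin{align*}
C(w,m)&:=\{\xi\in\cO^N\ |\ \ord_tf_j(t^w\xi)\ge m_j\textup{ for all }j\},\\
\mu(w,m)&:=|w|+\codim C(w,m)-b\cdot m,\qquad \mld(\bD):=\inf_{w,m}\mu(w,m).
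\end{align*}
Codimensions and components are taken modulo a large power of $t$. Write $\xi_\nu=\sum_l\xi_{\nu,l}t^l$. The equations of $C(w,m)$ are homogeneous when $\xi_{\nu,l}$ has weight $w_\nu+l$, so every component contains $0$. We record three elementary facts.
\begin{enumerate}
\item[(D1)] If $w'$ is positive and $w-w'\in\bZ^N_{\ge0}$, then $\mu(w',m)\le\mu(w,m)$. Also $f_j(t^w\xi)=t^{\delta_j}h_j$ with $\delta_j\in[0,1)$ and $h_j\in\bC[\xi][[t]]$, and rounding $m$ up to $\delta+\bZ^s_{\ge0}$ does not change $C(w,m)$. So it suffices to consider \emph{reduced} pairs, those with $w\in(0,1]^N$ and $m\in\delta+\bZ^s_{\ge0}$.
\item[(D2)] If $b_j=1$, then $\mu(w,m+e_j)\le\mu(w,m)$, by Krull's principal ideal theorem.
\item[(D3)] Taking $w=(1,\dots,1)$ gives $\mld(\bD)\le N-\sum b_j\mult f_j$.
\end{enumerate}

Let $\cV_n(I)$ be the set of the nonnegative numbers $\mld(\bD)$, where $\bD$ is finite, has coefficients in $I$, and $\dim\bD\le n$. By (D3), $\cV_n(I)\subset[0,n]$ and $\cV_0(I)=\{0\}$. We shall deduce Theorem \ref{main} from Propositions \ref{realize}, \ref{limit} and \ref{slice}. We begin with four lemmas.

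\begin{lem}\label{determinacy}
There is a constant $K$, depending only on $N$ and $b$, such that if $\mu(w,m)\le\rho$ for some $\rho\in[-1,N+1]$, then the same inequality holds for a reduced pair with $|m|\le K$.

If $\bD$ is finite and $\mld(\bD)\ge0$, then $\mld(\bD)$ is attained by a reduced pair. It does not change when the $f_j$ are modified by semi-invariant terms of the same characters and of sufficiently high order.
\end{lem}
\begin{proof}
In the notation of (D1) and Theorem \ref{bound}, we have $\mu(w,\delta+k)=|w|-b\cdot\delta+c(k)-b\cdot k$. This gives the first assertion. A finite datum has only finitely many reduced pairs with $|m|\le K$, and their contact loci depend only on a truncation of $f$. The remaining assertions follow by applying the first one to $\bD$ and to its modifications.
\end{proof}

\begin{lem}\label{eliminate}
Every element of $\cV_n(I)$ is given by a finite datum of dimension at most $n$ with $N\le2n$.
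\end{lem}
\begin{proof}
If every $f_j$ with $b_j=1$ has multiplicity at least $2$, then $N\le2n$ by (D3). Otherwise we may assume that $b_1=1$ and that $x_N$ occurs in $f_1$. The coordinate change $x_N\mapsto f_1$ and its inverse are given by semi-invariant series. For $w\in\Lambda\cap(0,1]^N$, every monomial of these series has $w$-degree in $w_N+\bZ_{\ge0}$. Hence the coordinate change induces automorphisms of all the spaces $(\cO/t^L)^N$, and we may assume $f_1=x_N$.

Let $\bar\bD$ be obtained by setting $x_N=0$, omitting $f_1$ and projecting $\Lambda$. By (D2), the number $\mu(w,(w_N+k,\bar m))$ is nonincreasing in $k\in\bZ$. For $k\gg0$ it equals $\mu_{\bar\bD}(\bar w,\bar m)$. So $\mld(\bar\bD)=\mld(\bD)$. Since $\dim\bar\bD=\dim\bD$, we conclude by induction on $N$.
\end{proof}

The next lemma is a form of the twisted arc formula (cf. \cite{DL,NS1}).

\begin{lem}\label{valuation}
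Let $\bD$ be a finite datum in which the $f_j$ are nonzero polynomials. For every $m$, the minimum of $|w|+\codim C(w,m)$ over the positive $w\in\Lambda$ equals the minimum of $A_{\bA^N}(v)$ over the $G$-integral valuations $v$ with center $0$ and $v(f_j)\ge m_j$ for all $j$. In particular,
$$\mld(\bD)=\mld_0\Big(\bA^N,\sum b_j\dv f_j;G\Big).$$
\end{lem}
\begin{proof}
Fix $w$, write $f_j(t^w\xi)=t^{\delta_j}h_j$, and consider $\bA^{N+1}$ with coordinates $\xi,t$. By reparametrization, the set of its arcs with $\ord t=1$ and $\ord h_j\ge m_j-\delta_j$ has codimension $1+\codim C(w,m)$. By \cite[Section 2]{ELM}, $\codim C(w,m)$ is therefore the minimum of $A_{\bA^{N+1}}(v')-1$ over the integer valued $v'$ centered on $\bA^{N+1}$ with $v'(t)=1$ and $v'(h_j)\ge m_j-\delta_j$.

Let $r=|G|$. The substitution $x=t^w\xi$ identifies $\bC(\xi,t^{1/r})$ with $\bC(x,t^{1/r})$. We have $\bC(x)^G\subset\bC(\xi,t)$ and
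$$dx_1\wedge\dots\wedge dx_N\wedge\frac{dt}{t}=t^{|w|}\,d\xi_1\wedge\dots\wedge d\xi_N\wedge\frac{dt}{t}.$$
So an extension of such a $v'$ restricts to a $G$-integral valuation $v$ of $\bC(x)$ with center $0$ and $v(f_j)\ge m_j$. By \eqref{prod}, $A_{\bA^N}(v)\le|w|+A_{\bA^{N+1}}(v')-1$.

Conversely, given $v$, take $w=(v(x_1),\dots,v(x_N))\in\Lambda$ and let $v'$ be the Gauss extension with $v'(t)=1$. It is integer valued on $\bC(x)^G(t)$. The field $\bC(\xi,t)$ is obtained from this one by adjoining roots of the $v'$-units $\xi_\nu^r$, so $v'$ is integer valued on it as well. For this $v'$ the last inequality is an equality.
\end{proof}

\begin{lem}\label{pia}
In Lemma \ref{valuation}, suppose that $b_1=\dots=b_c=1$, that the scheme $Y=(f_1=\dots=f_c=0)$ is klt of dimension $N-c\ge1$ at $0$, and that no $f_j$ with $j>c$ vanishes on this germ. Then
$$\mld(\bD)=\mld_0\Big(Y,\sum_{j>c}b_j\dv(f_j|_Y);G\Big).$$
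\end{lem}
\begin{proof}
Suppose first that the points with nontrivial stabilizer have codimension at least two both in $\bA^N$ and in $Y$. In view of Lemma \ref{valuation}, the assertion is then the precise inversion of adjunction of Nakamura and Shibata, which is the main theorem of \cite{NS1}.

To reduce to this case, let $G$ act on $\bA^1_y$ by a character. We claim that replacing a pair $(Y,\Delta)$ by $(Y\times\bA^1,\Delta+\dv y)$ does not change its minimal log discrepancy at the origin. One inequality follows from \eqref{prod}. For the other, let $v$ be $G$-integral on $Y$. Its values on semi-invariant functions define a homomorphism from a subgroup of the character group of $G$ to $\bQ/\bZ$. Extend this to all characters, and choose $q>0$ in the class assigned to $y$. The Gauss extension with $v'(y)=q$ is $G$-integral and has the same log discrepancy.

Now multiply both $\bA^N$ and $Y$ by two copies of the representation $\bA^N$, and add the $2N$ new coordinate hyperplanes to the boundaries. Neither side changes, and the codimension hypothesis holds.
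\end{proof}

\begin{prop}\label{realize}
For every $n$ we have $\cM_n(I)=\cV_n(I)$.
\end{prop}
\begin{proof}
We may assume $n\ge1$. Let $a\in\cM_n(I)$ be computed by a $G$-integral valuation $v$ on $Y$. Replacing $G$ by the inertia group of $v$ does not change $a$. So we may assume that $G$ is cyclic and fixes the center. Embed $Y$ equivariantly in a diagonal representation $\bA^N$, with the center at the origin. Near the origin, $Y$ is defined by $N-n$ semi-invariant polynomials, and each $D_j$ by one more. Lemma \ref{pia} gives $a\in\cV_n(I)$.

Conversely, let $a=\mld(\bD)\in\cV_n(I)$. Since $0\in\cM_n(I)$, we assume $a>0$. Let $f_1,\dots,f_c$ be the series with coefficient $1$, so that $N-c\le n$. By Lemma \ref{determinacy} we may assume that all the $f_j$ are polynomials.

Fix $l\gg0$. For $j\le c$, take finitely many monomials of degree at least $l$ with the character of $f_j$ which generate the same ideal as all such monomials. Replace $f_j$ by a general member of the linear system spanned by $f_j$ and these monomials. Again $a$ does not change. Away from the origin, the base ideal of this system is the ideal generated by the monomials of the new $f_j$. Indeed, any of these monomials times a large invariant power of any variable lies in the base ideal.

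For $y\in\bR^N_{\ge0}$ let $y(f_j)$ be the least $y$-degree of a monomial of $f_j$, and put
$$\psi(y):=|y|-\sum_{j\le c}y(f_j).$$
This function is convex, and it is at least $a$ on positive integral vectors. So $\psi\ge0$, and $\Sigma:=(\psi=0)$ is a rational polyhedral cone containing no positive vector. On $\Sigma$ each of the concave functions $y(f_j)$, $j\le c$, is linear, since their sum is.

Subdivide $\bR^N_{\ge0}$ into simplicial cones in such a way that $\Sigma$ is a union of cones and every new ray lies in $\Sigma$. For example, give height $0$ to the rays of $\Sigma$ and height $1$ to the unit vectors outside $\Sigma$, take the resulting regular subdivision, and triangulate it without adding rays.

Let $\sigma$ be a maximal cone, with primitive generators $y_1,\dots,y_N\in\bZ^N$. It gives a chart $\pi_\sigma\colon\bA^N\to\bA^N$, $x=\prod\tilde x_\nu^{y_\nu}$, and a diagonal group $G_\sigma=\Lambda/\sum\bZ y_\nu$ with $\bC(\tilde x)^{G_\sigma}=\bC(x)^G$. For $j\le c$ write
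\begin{equation}\label{pull}
\pi_\sigma^*f_j=\tilde f_j\prod_{y_\nu\in\Sigma}\tilde x_\nu^{\,y_\nu(f_j)}.
\end{equation}
We call the $\tilde f_j$, together with the $\tilde x_\nu$ for which $y_\nu\in\Sigma$, the \emph{boundary functions}. Let $\tilde\Delta$ be the sum of their divisors. Then
$$K_{\bA^N}+\tilde\Delta=\pi_\sigma^*\Big(K_{\bA^N}+\sum_{j\le c}\dv f_j\Big).$$
So $(\bA^N,\tilde\Delta)$ is log canonical near $\pi_\sigma^{-1}(0)$. Since $a>0$, none of its log canonical centers is contained in $\pi_\sigma^{-1}(0)$.

\begin{claim}\label{dlt}
At the generic point of a log canonical center of $(\bA^N,\tilde\Delta)$, the boundary functions that vanish there are part of a regular system of parameters.
\end{claim}
\begin{proof}[Proof of the Claim]
We work outside $\pi_\sigma^{-1}(0)$. There each $\tilde f_j$ is a general member of a linear system with monomial base ideal. On a toric log resolution of these ideals, the crepant pull-back of $\tilde\Delta$ is $\sum(1-\psi(y))E_y+\sum M_j$. Here $E_y$ is the toric divisor with primitive vector $y$, and the $M_j$ are general members of free systems. By Bertini's theorem, the generic point of a log canonical center on the resolution lies in the orbit of a cone contained in $\Sigma$.

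Since $\Sigma$ is a union of cones, the image of this point lies in the orbit of a face of $\sigma$ contained in $\Sigma$. The functions $y(f_j)$ are linear on this face, so the systems of the $\tilde f_j$ are free along its orbit. The claim follows from Bertini's theorem.
\end{proof}

\begin{claim}\label{deep}
On some chart there is a $G_\sigma$-integral valuation computing $a$ whose center $Z\subset\pi_\sigma^{-1}(0)$ lies in the zero loci of at least $c$ boundary functions.
\end{claim}
\begin{proof}[Proof of the Claim]
Choose $(w,m)$ with $\mu(w,m)=a$. By (D2), $\mu(w,m+k)\le a$ for every $k\in\bZ^c_{\ge0}\times\{0\}$. Lemma \ref{valuation} gives a $G$-integral valuation $v$ with center $0$ and $v(f_j)\ge m_j+k_j$ such that
$$a\le A_{\bA^N}(v)-\sum b_jv(f_j)\le\mu(w,m+k)\le a.$$
Hence $v$ computes $a$, and $v(f_j)=m_j+k_j$ for all $j$.

Extend $v$ to a chart on which it has a center. Suppose that fewer than $c$ boundary functions have positive value. By \eqref{pull}, the vector $(v(f_j))_{j\le c}$ then lies in one of finitely many proper linear subspaces of $\bR^c$, which do not depend on $k$. It suffices to choose $k$ so as to avoid them.
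\end{proof}

Let $Y$ be the scheme defined by the boundary functions that vanish on $Z$. Let $p\in Z$ be a general point and $G_p\subset G_\sigma$ its stabilizer. By Claim \ref{dlt}, $(\bA^N,\tilde\Delta)$ is dlt near $p$. Each of these functions defines a prime divisor near $p$, since two components would meet in a log canonical center where the function is not a parameter. By \cite[Theorems 4.16 and 4.19]{Kol13}, $Y_{\rm red}$ is the minimal log canonical center through $p$, and it is normal of the expected dimension. The scheme $Y$ is a generically reduced complete intersection, so it is reduced. By adjunction it is klt near $p$.

Put $\Delta'=\sum_{j>c}b_j\dv\pi_\sigma^*f_j$. The support of $\Delta'$ does not contain $Y$, because $(\bA^N,\tilde\Delta+\Delta')$ is log canonical near $p$. Also $Z\ne Y$, since $Z$ is not a log canonical center. By Claim \ref{deep},
$$\mld_Z(\bA^N,\tilde\Delta+\Delta';G_p)=a.$$
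Here $G_\sigma$ may be replaced by $G_p$, since the two quotients are \'etale locally isomorphic at $p$.

The minimal log discrepancy at a general point of $Z$ exceeds the one at its generic point by $\dim Z$ \cite[Proposition 2.1]{Amb99}. So Lemma \ref{pia}, applied at $p$, gives $\mld_Z(Y,\Delta'|_Y;G_p)=a$. Cutting $Y/G_p$ by $\dim Z$ general hyperplanes, we get $a\in\cM_{n'}(I)$ for some $n'$ with $1\le n'\le N-c\le n$. Finally $\cM_{n'}(I)\subset\cM_n(I)$, as we see by taking products with the pair $(\bA^1,\{0\})$.
\end{proof}

Limits of finite data need not be finite, and we now describe how $\mu$ varies along a component of $\Lambda$. Let $\bD$ be a datum with $\mld(\bD)\ge0$, and fix a monomial $x^{\alpha_j}$ of each $f_j$. Let $\Theta$ be a connected component of $\Lambda$ containing a positive vector. It is a rational affine subspace of $\bR^N$. Given $k\in\bZ^s$, put
$$m(w):=(\langle w,\alpha_j\rangle+k_j)_j\qquad(w\in\Theta).$$
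For every monomial $x^\alpha$ of $f_j$, the integer $\langle w,\alpha-\alpha_j\rangle$ is constant on $\Theta$. Hence $C(w,m(w))$ is the same set for all positive $w\in\Theta$. So $\varphi(w):=\mu(w,m(w))$ extends to an affine function on $\Theta$. We call $\varphi$ a \emph{branch} of $\bD$. It is \emph{minimal} if its infimum over the positive vectors of $\Theta$ is $\mld(\bD)$.

\begin{prop}\label{limit}
Let $\bD_i=(\Lambda_i,f_i,b_i)$, $i\ge1$, be finite data with the same $N$ and $s$. Suppose that the vectors $b_i$ are nondecreasing with limit $b$, and that the numbers $a_i=\mld(\bD_i)\ge0$ converge to $a$. Then:
\begin{enumerate}
\item $a_i\ge a$ for infinitely many $i$;
\item there is a datum $\bD=(\Lambda,f,b)$ with $\mld(\bD)=a$ which has a minimal branch $\varphi$;
\item if $b_i=b$ and $a_i\ne a$ for all $i$, then $\varphi$ can be taken nonconstant.
\end{enumerate}
\end{prop}
\begin{proof}
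Fix a nonprincipal ultrafilter on the indices. Limits and the words ``almost all'' refer to it. The ultrapower of $\bC$ is isomorphic to $\bC$ as a field, and we identify the two. Let $f_j$ be the series whose coefficients are the classes of the corresponding coefficients of the $f_{ij}$. It is nonzero, because (D3) bounds $\mult f_{ij}$. Fix a monomial $x^{\alpha_j}$ of $f_j$. It occurs in $f_{ij}$ for almost all $i$.

Let $M$ be the group of those $\alpha\in\bZ^N$ with $\langle\Lambda_i,\alpha\rangle\subset\bZ$ for almost all $i$, and put $\Lambda=\{w\ |\ \langle w,M\rangle\subset\bZ\}$. Then $\bD=(\Lambda,f,b)$ is a datum. Since $M$ is finitely generated, $\Lambda_i\subset\Lambda$ for almost all $i$.

Every vector of $\Lambda$ is a limit of vectors $w_i\in\Lambda_i$. Indeed, these limits form a closed subgroup of $\Lambda$ containing $\bZ^N$. If it were proper, some $\alpha\in\bZ^N\setminus M$ would be integral on it. But for almost all $i$ there is a $w_i\in\Lambda_i\cap[0,1]^N$ with $\langle w_i,\alpha\rangle\in[\frac13,\frac23]+\bZ$, a contradiction.

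\begin{claim}\label{semi}
Let $w_i\in\Lambda_i$ be a bounded sequence of positive vectors, and let $k\in\bZ^s$. For almost all $i$,
$$\codim C_{\bD}(w_i,m(w_i))\le\codim C_{\bD_i}(w_i,m(w_i)).$$
If $\lim w_i$ is positive, equality holds for almost all $i$.
\end{claim}
\begin{proof}[Proof of the Claim]
Almost all the $w_i$ lie in one component of $\Lambda$. The locus on the right is defined by the coefficients $F_{ijp}$ of $t^p$, $p<k_j$, in $t^{-\langle w_i,\alpha_j\rangle}f_{ij}(t^{w_i}\xi)$. These form a bounded number of polynomials in a fixed finite set of variables $\xi_{\nu,l}$. The corresponding polynomials $F_{jp}$ for $\bD$ do not depend on $i$. Each coefficient of $F_{jp}$ is the class of the corresponding coefficients of the $F_{ijp}$.

Let $e$ be the dimension of the zero set of the $F_{jp}$, and let $\mathfrak n$ be the ideal of the origin. There are $e$ linear forms $\ell_1,\dots,\ell_e$ and an integer $q$ with
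$$\mathfrak n^q\subset(F_{jp},\ell_1,\dots,\ell_e)+\mathfrak n^{q+1}.$$
This condition involves finitely many coefficients. By \L o\'s's theorem it holds, for almost all $i$, for the $F_{ijp}$ and suitable linear forms. By Nakayama's lemma, the zero set of the $F_{ijp}$ then has dimension at most $e$ at the origin. All its components contain the origin, so the inequality follows.

If $\lim w_i$ is positive, then the $F_{ijp}$ have bounded degree, and equality follows from \L o\'s's theorem.
\end{proof}

Approximate an arbitrary positive $w\in\Lambda$ by vectors of $\Lambda_i$. The equality in the Claim gives $a\le\mu_\bD(w,m(w))$ for every $k$. So $a\le\mld(\bD)$.

Next let $\bD_i'=(\Lambda_i,f_i,b)$. Since $b\ge b_i$, Lemma \ref{determinacy} gives reduced pairs $(w_i,m_i)$ with $|m_i|$ bounded and $\mu_{\bD_i'}(w_i,m_i)\le a_i$. For almost all $i$, the vector $w_i$ lies in a fixed component $\Theta$ of $\Lambda$, and $m_i=m(w_i)$ for a fixed $k$. Let $\varphi$ be the corresponding branch. By the Claim,
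$$a\le\mld(\bD)\le\varphi(w_i)\le\mu_{\bD_i'}(w_i,m_i)\le a_i$$
for almost all $i$. This proves (1) and (2).

If $b_i=b$, then the last inequality is an equality. So $a_i-\varphi(w_i)$ is a difference of two codimensions, hence an integer. It tends to $0$, so $\varphi(w_i)=a_i$ for almost all $i$. This proves (3).
\end{proof}

\begin{prop}\label{slice}
Let $\bD$ be a datum with $\mld(\bD)=a\ge0$ and with a minimal branch $\varphi$. There is a finite datum $\bD'$, whose coefficients are among those of $\bD$, such that $\mld(\bD')=a$ and $\dim\bD'\le\dim\bD$. If $\varphi$ is nonconstant, we can take $\dim\bD'<\dim\bD$.
\end{prop}
\begin{proof}
If $\varphi$ is constant, take a positive rational $w\in\Theta$ and put $\bD'=(\bZ^N+\bZ w,f,b)$.

Suppose that $\varphi$ is nonconstant. The positive vectors are dense in the rational polyhedron $\Theta\cap\bR^N_{\ge0}$. So the minimum of $\varphi$ on it is $a$, and it is attained at a rational point $w$. The set $S=\{\nu\ |\ w_\nu=0\}$ is nonempty, since $\varphi$ has no local minimum on $\Theta$.

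By (D2), increasing a $k_j$ with $b_j=1$ adds a nonpositive constant to $\varphi$, and by minimality this constant is zero. So we may assume
\begin{equation}\label{pos}
m_j(w)>0\quad\textup{whenever }b_j=1.
\end{equation}
Let $C$ be the contact locus of the branch and $C_0$ a component of least codimension. Let $Z\subset\bA^S\subset\bA^N$ be the closure of $\{\xi_S(0)\ |\ \xi\in C_0\}$, and put $e=\dim Z$.

\begin{claim}
We have $e\ge1$.
\end{claim}
\begin{proof}[Proof of the Claim]
The variety $Z$ is a cone for positive weights. So if $e=0$, then $\xi_S(0)=0$ on $C_0$. Let $\mathbf 1_S$ be the indicator vector of $S$. For positive $w'\in\Theta$, dividing $\xi_S$ by $t$ maps $C_0$ onto a subset of $C(w'+\mathbf 1_S,m(w'))$ of codimension $\codim C-\#S$. This last contact locus is the same for all $w'\in\Theta$ such that $w'+\mathbf 1_S$ is positive. These $w'$ form a neighborhood of $w$ in $\Theta$, on which
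$$a\le\mu(w'+\mathbf 1_S,m(w'))\le\varphi(w').$$
So $\varphi$ has a local minimum at $w$, a contradiction.
\end{proof}

Choose a positive $w^\circ\in\Theta$ and put $u=w^\circ-w$. Each $f_j$ is homogeneous for $u$, say of degree $d_j$, and $u_\nu>0$ for $\nu\in S$. Therefore $f_j$ is a power series in the variables outside $S$ whose coefficients are polynomials in the variables $x_S$.

Call $v\in\bZ^N+\bZ w$ \emph{allowed} if its entries are zero on $S$ and positive elsewhere. By what we have just said, $C(v,m)$ and $\mu(v,m)$ make sense for allowed $v$. For small $\epsilon>0$ we have $C(v,m)=C(v+\epsilon u,m+\epsilon d)$, where $d=(d_j)_j$. Letting $\epsilon\to0$ gives
\begin{equation}\label{closure}
\mu(v,m)\ge a\quad\textup{for all allowed }v.
\end{equation}
Also $C(w,m(w))=C$. Let $J$ be the set of $j$ such that $f_j$ vanishes on $Z$. If $m_j(w)>0$, then $j\in J$. By \eqref{pos}, $J$ contains every $j$ with $b_j=1$.

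Choose $T\subset S$ with $\#T=e$ such that $Z\to\bA^T$ is dominant. For $\zeta\in Z$ we define a finite datum $\bD_\zeta$ in the $N-e$ variables outside $T$. Its series are $f_j(\zeta+x)|_{x_T=0}$ for $j\in J$, with coefficients $b_j$. Its group is the projection of $\bZ^N+\bZ w$. Then $\dim\bD_\zeta=\dim\bD-e$. We show that $\mld(\bD_\zeta)=a$ for very general $\zeta$.

For allowed $v$, let $\bar v$ be obtained by deleting the entries in $T$ and replacing the remaining zeros by $1$. Every vector of the new group lying in $(0,1]^{N-e}$ has this form. For $m\in\bR^J$, extended by zero to $\bR^s$, put
$$C_\zeta(v,m):=\{\xi\in C(v,m)\ |\ \xi_T=\zeta_T,\ \xi_S(0)=\zeta\}\subset\cO^{N-e}.$$
Then
\begin{equation}\label{mu}
\mu_{\bD_\zeta}(\bar v,m)=|v|+\codim C_\zeta(v,m)-b\cdot m.
\end{equation}

We first bound $\mld(\bD_\zeta)$ from above. The component $C_0$ is preserved by $\xi(t)\mapsto\lambda^w\xi(\lambda t)$. Letting $\lambda\to0$, we see that it contains the constant arc $\zeta$. Modulo $t^L$, the condition $\xi_T=\zeta_T$ consists of $Le$ equations. For general $\zeta$ the map $Z\to\bA^T$ is quasi-finite at $\zeta$, so these equations imply $\xi_S(0)=\zeta$ on $C_0$ near the constant arc. Hence $\codim C_\zeta(w,m(w)|_J)\le\codim C$. Since $m_j(w)\le0$ for $j\notin J$, formula \eqref{mu} gives $\mld(\bD_\zeta)\le\varphi(w)=a$.

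For the opposite inequality it is enough to consider the countably many pairs $(v,m)$ with $m$ rational. By \eqref{closure} and \eqref{mu}, it then suffices to prove the following.

\begin{claim}
For fixed $(v,m)$ and general $\zeta\in Z$, we have $\codim C(v,m)\le\codim C_\zeta(v,m)$.
\end{claim}
\begin{proof}[Proof of the Claim]
Let $q$ be the right hand side, and work modulo $t^L$ with $L$ large. The union of the $C_\zeta(v,m)$ has a component of dimension $e+L(N-e)-q$ which dominates $\bA^T$. By generic smoothness, near a general point this component is the image of a formal immersion $(z,\eta)\mapsto(z,\xi'(z,\eta;t))$, where $z$ is the coordinate on $\bA^T$ and $\xi'$ collects the entries outside $T$.

The contact conditions hold identically in $z$ and $\eta$. So they continue to hold when we substitute $z+z_1t+\dots+z_{L-1}t^{L-1}$ for $z$. This gives a formal map to $C(v,m)$ with $LN-q$ parameters. It is an immersion, because $\xi_T$ determines $z,z_1,\dots,z_{L-1}$, and it restricts to the given immersion when all $z_l$ vanish. Hence $\codim C(v,m)\le q$.
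\end{proof}

So we may take $\bD'=\bD_\zeta$ for a very general $\zeta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{realize} we may work with $\cV_n(I)$. Let $a_i\in\cV_n(I)$ converge to $a$, with $a_i\ne a$ for all $i$. By Lemma \ref{eliminate}, $a_i=\mld(\bD_i)$ for finite data of dimension at most $n$ in at most $2n$ variables. Since $\inf I>0$, (D3) bounds the number of series. After passing to a subsequence, $N$ and $s$ are constant, and each coefficient is either constant or increases strictly to $1$.

Proposition \ref{limit}(1) shows that the sequence $a_i$ cannot be strictly increasing. This proves the ACC.

Let $\bD$ and $\varphi$ be given by Proposition \ref{limit}. The coefficients of $\bD$ lie in $I$. If some coefficient increases strictly to $1$, then $\dim\bD\le n-1$. Otherwise $\dim\bD\le n$ and $\varphi$ is nonconstant. In both cases Proposition \ref{slice} gives $a\in\cV_{n-1}(I)$.

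Conversely, let $a=\mld(\bD)\in\cV_{n-1}(I)$. Add a variable that occurs in no $f_j$, and replace $\Lambda$ by $\Lambda\times\frac1r\bZ$. This shows that $a+\frac1r\in\cV_n(I)$ for every $r\ge1$. So the set of accumulation points of $\cV_n(I)$ is $\cV_{n-1}(I)$. As this is contained in $\cV_n(I)$, the latter is closed.

Finally, $\cV_n(I)$ is compact and is well ordered by $\ge$. Its $n$-th derived set is $\{0\}$, and $0$ is its last element. Its order type is therefore $\omega^n+1$.
\end{proof}

\section{Proof of Theorem \ref{bound}}

We reduce the theorem to the case of polynomials of bounded degree, which is Lemma \ref{family} below.

Assume that the theorem fails. Then there is a sequence of examples in which the least value of $|k|$ among the solutions of $c(k)-b\cdot k\le\rho$ tends to infinity. In each example fix a solution $k$ with $|k|$ least, and a component $C$ of its contact locus of codimension $c(k)$, with the reduced structure. We omit the index of the example.

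Let $\xi\in C$ be general. Let $T_\xi\subset\cO^N$ be the tangent space of $C$ at $\xi$, that is, the preimage of the tangent space modulo a large power of $t$.

\begin{claim}
$T_\xi$ is an $\cO$-submodule of $\cO^N$.
\end{claim}
\begin{proof}[Proof of the Claim]
Every $\theta\in T_\xi$ is tangent to a formal curve $\xi(\epsilon,t)\in\bC[[\epsilon,t]]^N$ through $\xi$ along which $h_j\equiv0\bmod t^{k_j}$ for all $j$. The curve $\xi(t\epsilon,t)$ satisfies the same congruences. It lies in $C$, since $\xi$ is on no other component. Its tangent vector is $t\theta$.
\end{proof}

Choose an entry of least order among all entries of all vectors of $T_\xi$. Pass to the submodule on which that coordinate vanishes, and repeat. After renumbering the coordinates we get integers $0\le\lambda_1\le\dots\le\lambda_N$ with the following property. For every $q$, the projection of $T_\xi$ to the first $q$ coordinates has image of colength $\lambda_1+\dots+\lambda_q$, and its kernel lies in $t^{\lambda_{q+1}}\cO^N$. We may take the same numbering and the same integers for all $\xi$ in a dense open subset of $C$.

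After passing to a subsequence of the examples, there are fixed integers $q\in\{0,\dots,N\}$ and $D\ge1$ such that
$$\beta:=\lambda_1+\dots+\lambda_q=o(|k|),\qquad D\lambda_{q+1}\ge|k|\quad\textup{if }q<N.$$
Put $n=N-q$ and write $\xi=(z,y)\in\cO^q\times\cO^n$. By generic smoothness, the image of $C$ in $\cO^q$ has codimension $\beta$. For general $(z,y)\in C$, the component through $y$ of the fiber over $z$ has codimension $c(k)-\beta$ in $\cO^n$. Reduction modulo $t^{\lambda_{q+1}}$ has zero differential on this component, so the component lies in $y+t^{\lambda_{q+1}}\cO^n$.

Let $P$ be the affine space of $s$-tuples $(g_1,\dots,g_s)$ of polynomials of degree less than $D$ in $x_1,\dots,x_n$. Consider the ideals
$$\mathfrak b_j=(g_j)+(x_1,\dots,x_n)^D$$
on $P\times\bA^n$. They do not depend on the example. The Taylor polynomials of the series $h_j(z,y+x)$ define an arc $g\in P(\cO)$. In the notation of Lemma \ref{family}, the previous paragraph and the choice of $D$ give
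$$c_g(k)-b\cdot k\le c(k)-\beta-b\cdot k\le\rho-\beta.$$
The lemma yields a vector $k'$ with
$$|k'|\le K_P(1+R+\beta),\qquad c_g(k')-b\cdot k'\le\rho-\beta.$$

There are finitely many possibilities for $k'$, so a single $k'$ works for a dense set of points $(z,y)\in C$. For each of them, $y+C_g(k')$ is contained in the fiber over $z$ of the contact locus of the $h_j$ with orders $k'$. These $z$ are dense in a set of codimension $\beta$. Therefore $c(k')-b\cdot k'\le\rho$. Far along the sequence we have $|k'|<|k|$, which contradicts the choice of $k$. It remains to prove the lemma.

\begin{lem}\label{family}
Let $P$ be a reduced affine scheme of finite type, let $\mathfrak b_1,\dots,\mathfrak b_s$ be ideals on $P\times\bA^n$, and fix $b\in\bR^s_{>0}$. For $g\in P(\cO)$ and $k\in\bZ^s_{\ge0}$ put
$$C_g(k):=\{x\in\cO^n\ |\ \ord_{(g,x)}\mathfrak b_j\ge k_j\textup{ for all }j\},\qquad c_g(k):=\codim C_g(k).$$
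There is a constant $K_P\ge1$ such that, for all $g$ and all $\rho\in\bR$, if $c_g(k)-b\cdot k\le\rho$ has a solution, then it has one with $|k|\le K_P(1+|\rho|)$.
\end{lem}
\begin{proof}
We use induction on $\dim P$, starting from the empty scheme. Every arc lies in an irreducible component, so we may assume that $P$ is irreducible. If some $\mathfrak b_j$ is zero, take $k=\lceil|\rho|/b_j\rceil e_j$. So we assume that all the $\mathfrak b_j$ are nonzero.

Blow up the $\mathfrak b_j$ and apply weak toroidalization \cite[Theorem 1.1]{ADK}. We obtain proper birational morphisms $W\to P\times\bA^n$ and $Q\to P$ from smooth varieties, simple normal crossing divisors $E=\sum E_i$ on $W$ and $F=\sum F_l$ on $Q$, and a morphism $\phi\colon W\to Q$ over $P$, such that:
\begin{itemize}
\item $W\setminus E\to P\times\bA^n$ is an open immersion;
\item $\phi^*F_l=\sum_iM_{li}E_i$, and $\phi^*\Omega_Q(\log F)$ is a subbundle of $\Omega_W(\log E)$;
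\item $\mathfrak b_j\cdot\mathcal O_W$ is the ideal of a divisor $\sum_ik_{ji}E_i$.
\end{itemize}
The form $dx_1\wedge\dots\wedge dx_n$ gives a section of the determinant of the quotient bundle $\Omega_W(\log E)/\phi^*\Omega_Q(\log F)$. Its divisor has the form $\sum\kappa_iE_i$. For a vector $w=(w_i)$ of nonnegative integers put
$$k(w):=\Big(\sum_ik_{ji}w_i\Big)_j,\qquad\kappa(w):=\sum_i\kappa_iw_i,\qquad\ell(w):=\kappa(w)-b\cdot k(w).$$

Let $g$ be an arc on $Q$ whose contact orders with the $F_l$ are finite. We use the same letter for its image in $P$. Let $X_g(w)\subset\cO^n$ be the image of the set of arcs on $W$ that lie over $g$ and have contact order $w_i$ with each $E_i$.

\begin{claim}\label{strata}
If $X_g(w)$ is nonempty, it is a cylinder of pure codimension $\kappa(w)$ contained in $C_g(k(w))$. In this case $X_g(w')$ is also nonempty for every $w'$ with the same support as $w$ and with $Mw'=Mw$.
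\end{claim}
\begin{proof}[Proof of the Claim]
Let $s_i$ be the canonical section of the line bundle of $E_i$. Let $W^w$ be the scheme over $W\times\operatorname{Spec}\cO$ of trivializations $\eta_i$ of these bundles with $s_i=t^{w_i}\eta_i$. It is smooth over $\cO$, and its relative cotangent bundle is the pull-back of $\Omega_W(\log E)$. Its sections are the arcs on $W$ with contact orders $w$. Define $Q^{Mw}$ in the same way.

By the subbundle property, the induced morphism $W^w\to Q^{Mw}$ is smooth. So its fiber $V$ over the section $g$ is smooth over $\cO$. The morphism $V\to\bA^n_\cO$ is an open immersion on generic fibers, and its Jacobian has order $\kappa(w)$ along every section. By the change of variables lemma \cite[Lemma 9.2]{Loo}, the image $X_g(w)$ of $V(\cO)$ is a cylinder, and on jets of high order the fibers of this map have dimension $\kappa(w)$. This proves the first assertion.

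The special fiber of $V$ does not change when $w$ is replaced by $w'$. The second assertion follows from Hensel's lemma.
\end{proof}

Choose a proper closed subset $P_0\subset P$ containing the image of $F$, such that $Q\to P$ is an isomorphism over $P\setminus P_0$ and $W\setminus E$ meets every fiber over $P\setminus P_0$. The induction hypothesis gives a constant $K_0$ for $P_0$, and it settles the arcs contained in $P_0$. So let $g$ be an arc not contained in $P_0$, lifted to $Q$, and suppose that $c_g(k)-b\cdot k\le\rho$.

The sets $X_g(w)$ cover $\cO^n$ up to the zero set of a nonzero polynomial over $\cO$. That zero set lies in cylinders of arbitrarily large codimension. A cylinder covered by countably many cylinders is covered by finitely many of them. Hence some $X_g(w)$ of codimension at most $c_g(k)$ meets $C_g(k)$. For this $w$ we have $k(w)\ge k$, and so $\ell(w)\le\rho$. We call $E_i$ \emph{vertical} if it lies in $\phi^{-1}(F)$, and \emph{horizontal} otherwise.

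\noindent{\bf Case 1.} Some vertical $E_i$ has $w_i\ge K_0(1+|\rho|)$.

Take an arc $\gamma$ on $W$ over $g$ with contact orders $w$. Choose formal coordinates at $\gamma(0)$ in which the components of $E$ are coordinate hyperplanes. Let $\gamma_\lambda$ be obtained from $\gamma$ by multiplying the coordinate of $E_i$ by $\lambda\in\bC$, and let $(g_\lambda,x_\lambda)$ be its image on $P\times\bA^n$. The coefficients of this arc are polynomials in $\lambda$.

For $\lambda\ne0$ the arc $\gamma_\lambda$ has contact orders $w$. By Claim \ref{strata}, $C_{g_\lambda}(k(w))$ then has codimension at most $\kappa(w)$ at $x_\lambda$. By upper semicontinuity of fiber dimension, the same holds for $\lambda=0$. Thus
$$c_{g_0}(k(w))-b\cdot k(w)\le\rho.$$
The arc $g_0$ lies in $P_0$. By induction there is a $k'$ with $|k'|\le K_0(1+|\rho|)\le w_i$ and $c_{g_0}(k')-b\cdot k'\le\rho$. Since $g\equiv g_0\bmod t^{w_i}$, we have $C_g(k')=C_{g_0}(k')$. So $k'$ is the required solution.

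\noindent{\bf Case 2.} Every vertical $E_i$ has $w_i<K_0(1+|\rho|)$.

The horizontal entries do not affect $Mw$. By Claim \ref{strata}, $X_g(w)$ stays nonempty when we replace the positive horizontal entries of $w$ by arbitrary positive integers.

If the coefficients of $\ell$ at these entries are all nonnegative, we replace each entry by $1$, and $\ell$ does not increase. Otherwise we choose one such entry with negative coefficient and replace the others by $1$. We then give the chosen entry the least positive value that makes $\ell\le\rho$.

In both situations we obtain $w'$ with $X_g(w')\ne\emptyset$, $\ell(w')\le\rho$ and $|w'|\le K_1(1+|\rho|)$, where $K_1$ depends only on $K_0$ and the linear function $\ell$. By Claim \ref{strata},
$$c_g(k(w'))-b\cdot k(w')\le\ell(w')\le\rho.$$
Since $k(w')$ is linear in $w'$, the lemma follows.
\end{proof}

\end{document}
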